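\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=16cm,textheight=22cm,centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\ad}{\mathrm{ad}}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gal}{Gal}
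\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\pr}{pr}

\title{Incommensurable Hyperbolic Manifolds Sharing Most of Their Spectra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In every dimension $n\geq 2$ we construct arbitrarily many pairwise incommensurable closed hyperbolic $n$-manifolds of equal volume which share, with multiplicities, all but an arbitrarily small proportion of their Laplace eigenvalues and of their geodesic lengths. For two arithmetic commensurability classes, we show that the supremum of the shared proportion of lengths is $1$ if the groups are inner forms of each other, and $0$ otherwise.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\X$ be a rank one symmetric space of non-compact type, and let $\mathcal{G}$ be the identity component of its isometry group. By a \emph{manifold} we mean a quotient $M=\Gamma\backslash\X$ by a torsion-free co-compact lattice $\Gamma<\mathcal{G}$. Write $m^{\Delta}_M(t)$ for the multiplicity of $t$ as a Laplace eigenvalue, and $m^{L}_M(t)$ for the number of primitive oriented closed geodesics of length $t$. For $*\in\{\Delta,L\}$ put
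\begin{equation}\label{eq:dist}
 d_*(M,M'):=\limsup_{x\to\infty}
 \frac{\sum_{t\leq x}\lvert m^*_M(t)-m^*_{M'}(t)\rvert}
      {\sum_{t\leq x}\left(m^*_M(t)+m^*_{M'}(t)\right)}\in[0,1].
\end{equation}
Thus $1-d_*(M,M')$ is the proportion of the spectrum which $M$ and $M'$ have exactly in common. Reid \cite{Re14} asked whether hyperbolic manifolds with the same spectrum are commensurable. We study the density form of this question: \emph{does a sufficiently large proportion of the spectrum determine the commensurability class?}

For arithmetic real hyperbolic $n$-manifolds the whole spectrum does determine it if $n=2$ by Reid \cite{Re92}, if $n=3$ by Chinburg--Hamilton--Long--Reid \cite{CHLR}, and for all $n\not\equiv 1 \pmod 4$ by Prasad--Rapinchuk \cite{PR}. If $n=2,3$, an initial segment of the length spectrum depending on the volume is enough \cite{LMPT}. In the opposite direction, Futer--Millichap \cite{FM} built incommensurable $3$-manifolds whose length spectra agree up to any given length; see also \cite{Li}. These agreements concern finitely many geodesics. The Jacquet--Langlands correspondence \cite{JL} makes certain incommensurable surfaces share a positive proportion of their eigenvalues, and in higher rank it yields isospectral incommensurable manifolds \cite{LSV}. Density versions of spectral rigidity were proposed by Elstrodt--Grunewald--Mennicke \cite{EGM} and studied by Kelmer \cite{Ke}, who found non-isospectral pairs with $d_L$ arbitrarily small. His pairs are commensurable.

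We answer the density question negatively in every dimension, even when both spectra are given and the manifolds are arithmetic.

\begin{theorem}\label{thm:main}
Suppose $\X$ is a real, complex or quaternionic hyperbolic space. For any $r\geq 2$ and $\epsilon>0$ there are pairwise incommensurable congruence arithmetic manifolds $M_1,\dots,M_r$ of the same volume such that
$$ d_{\Delta}(M_i,M_j)<\epsilon,\qquad d_L(M_i,M_j)<\epsilon\qquad\text{for all } i,j. $$
\end{theorem}

We also determine which commensurability classes can be brought close to each other. An arithmetic class is given by a number field $k$, an archimedean place $v_0$, and an absolutely almost simple, simply connected, anisotropic $k$-group $G$. Here $G(k_{v_0})$ is a finite cover of $\mathcal{G}$, and $G(k_v)$ is compact at the other archimedean places. We embed $k$ in $\C$ through $v_0$. Two classes are \emph{inner equivalent} if, after possibly applying complex conjugation to one of them, their fields coincide and their groups are inner forms of each other. For real hyperbolic manifolds of dimension $3$ or of even dimension, this only means that the invariant trace fields agree.

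\begin{theorem}\label{thm:dich}
(1) Given finitely many inner equivalent arithmetic classes, $*\in\{\Delta,L\}$ and $\epsilon>0$, there are congruence manifolds $M_i$ of the same volume, one in each class, with $d_*(M_i,M_j)<\epsilon$ for all $i,j$.

\noindent (2) If the classes of two arithmetic manifolds $M,M'$ are not inner equivalent, then $d_L(M,M')=1$.
\end{theorem}

So any positive proportion of the lengths determines the trace field. The Cayley plane is a true exception in Theorem \ref{thm:main}: a $k$-group of type $F_4$ is determined by its real forms, so there inner equivalence is commensurability.

Inner forms differ at finitely many primes, and only part of the spectrum transfers at those primes. For principal congruence subgroups of $\mathrm{SL}_2$, the principal series and the split conjugacy classes do not transfer, and they keep a fixed share as the level grows. We use instead the exponentials of very eccentric lattices in the Lie algebra. If the lattice is concentrated along an elliptic Cartan subalgebra, most conjugacy classes transfer with equal multiplicities. If its dual is, the same holds for most representations, by Waldspurger's theorem on Fourier transforms. These lattices are built in \S 2. In \S 3 we remove the endoscopic terms of the trace formula by prescribing tori at auxiliary places. The removal of such terms by local conditions goes back to Kottwitz \cite{Ko88}, and our choice of tori is modelled on the generic elements of Prasad--Rapinchuk \cite{PR}.

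Our results do not decide Reid's original question. We also do not know the analogue of Theorem \ref{thm:dich} (2) for eigenvalues, since we cannot exclude accidental coincidences among them.

\begin{conjecture}
Under the hypothesis of Theorem \ref{thm:dich} (2) one has $d_{\Delta}(M,M')=1$.
\end{conjecture}

\section{An Approximate Matching of Compact Open Subgroups}

\subsection{Transfer and Fourier Transform}

Let $F/\Q_p$ be a finite extension. Let $G_0$ be a quasi-split, absolutely almost simple, simply connected $F$-group, and let $G_1,\dots,G_r$ be inner twists of it. Write $\fg_i$ for the Lie algebra of $G_i(F)$, and $\langle\cdot,\cdot\rangle$ for the Killing form composed with $\Tr_{F/\Q_p}$. A \emph{lattice} is a $\Z_p$-lattice, and $L^{\perp}$ is the dual of a lattice $L$.

Fix a character $\psi$ of $\Q_p$ with kernel $\Z_p$. The Fourier transform $\widehat{\phi}$ is taken with respect to $\psi(\langle\cdot,\cdot\rangle)$ and the self-dual measure, which we transport to $G_i(F)$ by $\exp$. Inner twists preserve the Killing form and the rationality of invariant top forms. Hence these measures correspond to each other, and the set of volumes of lattices in $\fg_i$ does not depend on $i$. Let $\chi:\fg_i\to(\mathrm{Lie}\,G_0/\!/G_0)(F)$ be the Chevalley map. The Weyl discriminant, on the Lie algebra or on the group, is denoted by $D$.

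\begin{definition}
(1) Test functions on the $\fg_i$, or on the $G_i(F)$, \emph{match} if their stable orbital integrals agree at every strongly regular stable class of $G_0$. The integral is $0$ if the class does not occur in $G_i$.

\noindent (2) Let $T\subset G_0$ be a maximal torus. A test function is \emph{of type $T$} if its transfer vanishes for every endoscopic datum $H$ to which $T$ does not transfer.
\end{definition}

By the Weyl integration formula, functions $\phi_i$ on $\fg_i$ match if and only if the measure $\chi_*(\phi_i\,dY)$ is independent of $i$.

\begin{theorem}\label{thm:wald}
There are constants $c_i$ of absolute value $1$ such that the $c_i\widehat{\phi}_i$ match whenever the $\phi_i\in C_c^{\infty}(\fg_i)$ match. If $\phi_i$ is of type $T$, so is $\widehat{\phi}_i$.
\end{theorem}
\begin{proof}
If $\phi^H$ is an endoscopic transfer of $\phi$, then $\widehat{\phi^H}$ multiplied by a quotient of Weil constants is a transfer of $\widehat{\phi}$. This is Waldspurger's theorem \cite{Wa}, completed by Ng\^o \cite{Ng}; see \cite[Theorem 4.1.3]{KV}. Take $H=G_0$ for the first assertion and $\phi^H=0$ for the second.
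\end{proof}

\subsection{Eccentric Lattices}

For a subset $A$ of $\fg_i$ or of $G_i(F)$ write $A(\delta):=\{Y\in A : \lvert D(Y)\rvert\geq\delta\}$.

\begin{definition}
Let $0<\eta<1$. Lattices $L_i\subset\fg_i$ are \emph{$\eta$-matching} if they have the same volume and, for some $\delta>0$, the functions $\id_{L_i(\delta)}$ match and $\Vol L_i(\delta)\geq(1-\eta)\Vol L_i$. They are \emph{$\eta$-matching along $T$} if moreover the centralizer of every element of $L_i(\delta)$ is stably conjugate to $T$.
\end{definition}

Both properties are preserved when all the $L_i$ are multiplied by the same power of $p$.

\begin{proposition}\label{prop:lat}
Let $T\subset G_0$ be a maximal torus which transfers to every $G_i$, and let $0<\eta<1$.

\noindent (1) There are lattices $L_i$ which are $\eta$-matching along $T$.

\noindent (2) If $[F:\Q_p]>r$, they can be chosen so that the $L_i^{\perp}$ are also $\eta$-matching along $T$.
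\end{proposition}

\begin{remark}
Such a torus always exists. Indeed $G_0$ has elliptic maximal tori \cite[Theorem 6.21]{PlR}, and these transfer to all inner twists \cite[\S 10]{Ko86}.
\end{remark}

The proof rests on the following computation. In it $\fg$ is one of the $\fg_i$, the Lie algebra $\ft$ of $T$ is embedded in $\fg$, and $\pr:\fg\to\ft$ is the orthogonal projection.

\begin{lemma}\label{lem:push}
Let $\fa\oplus\fb$ be a lattice in $\ft$, and let $s:\fb\to\fg$ be a $\Z_p$-linear map with $\pr\circ s=\mathrm{id}$. Consider a sequence of lattices
\begin{equation}\label{eq:shape}
 L^{(n)}=\fa\oplus p^n s(\fb)\oplus p^{2n}C^{(n)}\subset\fg,
\end{equation}
where the $C^{(n)}$ stay in a bounded set. Fix $\delta>0$. For large $n$ we have
$$ L^{(n)}(\delta)=\fa(\delta)+p^ns(\fb)+p^{2n}C^{(n)}. $$
Moreover, the Haar probability measure of $L^{(n)}$ restricted to $L^{(n)}(\delta)$, and that of $\fa\oplus p^n\fb$ restricted to $\fa(\delta)+p^n\fb$, have the same image under $\chi$.
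\end{lemma}
\begin{proof}
For $Z$ small we have $\lvert D(a+Z)-D(a)\rvert<\delta$ for all $a\in\fa$. The first assertion follows from the ultrametric inequality.

The set $\fa(\delta)$ is compact and open in $\fa$, and $\chi|_{\ft}$ is \'etale at its points. So on a compact open neighbourhood of $\fa(\delta)$ in $\fg$ there is a locally analytic map $\rho$ to $\ft$, equal to the identity on $\ft$, with $\chi\circ\rho=\chi$. Its differential at $a\in\fa(\delta)$ is $\pr$, because $d\chi_a$ kills $[\fg,a]=\ft^{\perp}$. For fixed $c\in C^{(n)}$, Taylor expansion gives
$$ \rho\left(a+p^ns(b)+p^{2n}c\right)=a+p^nb+p^{2n}E(a,b),\qquad (a,b)\in\fa(\delta)\times\fb, $$
where $E$ is bounded and Lipschitz, uniformly in $n$ and $c$. Write $E=E_1+E_2$ according to $\ft=\Q_p\fa\oplus\Q_p\fb$. For large $n$ the map
$$ (a,b)\mapsto\left(a+p^{2n}E_1(a,b),\ b+p^nE_2(a,b)\right) $$
is an isometry of the compact space $\fa(\delta)\times\fb$ into itself. It is therefore bijective and measure preserving. Integrating over $c$ proves the second assertion.
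\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lat}]
Suppose that $\fa$ contains a regular element. Then $D$ is a non-zero polynomial on $\Q_p\fa$, so $\fa(\delta)$ has relative measure at least $1-\eta$ for small $\delta$. By Lemma \ref{lem:push}, lattices $L_i^{(n)}$ of equal volume and of the shape \eqref{eq:shape}, with $\fa$ and $\fb$ independent of $i$, are $\eta$-matching along $T$ for large $n$. Fix embeddings $\iota_i:\ft\to\fg_i$ realizing the transfer of $T$.

(1) Take $\fb=0$, any lattice $\fa\subset\ft$, and $L_i^{(n)}=\iota_i(\fa)\oplus p^{2n}C_i$. The lattices $C_i\subset\iota_i(\ft)^{\perp}$ are chosen to make the volumes equal.

(2) Let $\iota_i'$ be a $G_i(F)$-conjugate of $\iota_i$ with a different image, and let $Y\in\ft$ be regular. The $r$ equations $\langle\iota_i(Y),\iota_i'(Y')\rangle=0$ are $\Q_p$-linear, so they have a non-zero solution $Y'\in FY$. Fix lattices $\Z_pY\oplus\fb$ and $\Z_pY'\oplus\fb'$ in $\ft$.

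We now work with one index $i$ and drop it. Put $y=\iota(Y)$, $y'=\iota'(Y')$, $\ft_1=\iota(\ft)$ and $\ft_2=\iota'(\ft)$. By regularity $y\notin\ft_2$ and $y'\notin\ft_1$. Subspaces and dimensions are taken over $\Q_p$. If $t=\dim\ft$, then $\dim\fg\geq 3t$. For a subspace $A$, the orthogonal projection $A^{\perp}\to\ft_j$ is onto if and only if $A\cap\ft_j=0$. In particular $y'^{\perp}$ projects onto $\ft_1$.

Consider the $t$-dimensional subspaces $U$ with $y\in U\subset y'^{\perp}$. The conditions that $U$ projects bijectively to $\ft_1$ and that $U\cap\ft_2=0$ define non-empty Zariski open subsets of a Grassmannian. Choose $U$ satisfying both. Then $U^{\perp}$ contains $y'$ and projects onto $\ft_2$. So there is $U'$ with $y'\in U'\subset U^{\perp}$ which projects bijectively to $\ft_2$. Let $s:\ft\to U$ and $s':\ft\to U'$ be the inverses of these projections, so that $s(Y)=y$ and $s'(Y')=y'$.

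Write $\fg=U\oplus V\oplus U''$ with $U\oplus V=U'^{\perp}$. Then $V\neq0$, and $U''$ is in duality with $U'$. Let $P_1\oplus P_2\subset U''$ be dual to $\Z_py'\oplus s'(\fb')$, summand by summand. For a lattice $C\subset V$ put
$$ L^{(n)}=\Z_py\oplus p^ns(\fb)\oplus p^{2n}C\oplus p^{3n}P_2\oplus p^{4n}P_1. $$
We choose $C$ so that the volume of $L^{(0)}$, hence of every $L^{(n)}$, is independent of $i$. Passing to the dual basis gives
$$ p^{4n}\left(L^{(n)}\right)^{\perp}=\Z_py'\oplus p^ns'(\fb')\oplus p^{2n}C'^{(n)} $$
with $C'^{(n)}$ bounded. Both sequences have the shape \eqref{eq:shape}, the first for $\iota$ and the second for $\iota'$.
\end{proof}

\subsection{From Lattices to Subgroups}

The characters below are the simplest case of Howe's orbit method \cite{Ho}.

\begin{proposition}\label{prop:group}
Let $L_i\subset\fg_i$ be lattices of the same volume. For large $m$, the sets $K_i=\exp(p^mL_i)$ are torsion-free compact open subgroups of the same volume, with the following properties.
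\begin{itemize}
\item[(L)] If the $L_i$ are $\eta$-matching, then for some $\delta>0$ the functions $\id_{K_i(\delta)}$ match and $\Vol K_i(\delta)\geq(1-\eta)\Vol K_i$.
\item[($\Delta$)] Suppose the $L_i^{\perp}$ are $\eta$-matching along $T$. Then there are torsion-free compact open groups $J_i\triangleright K_i$ with $J_i/K_i$ abelian, and sets $\Xi_i$ of characters of $J_i/K_i$ with $\lvert\Xi_i\rvert\geq(1-\eta)[J_i:K_i]$, such that the idempotents
$$ e_i:=\frac{1}{\Vol J_i}\sum_{\xi\in\Xi_i}\xi\cdot\id_{J_i} $$
are of type $T$ and the $c_ie_i$ match.
\end{itemize}
\end{proposition}
\begin{proof}
The first assertion follows from the Campbell--Hausdorff formula. On a small stably invariant neighbourhood of $0$, the exponential preserves $\lvert D\rvert$, centralizers, conjugacy, stable conjugacy and the cohomological invariant of a stably conjugate pair. Hence it preserves stable and $\kappa$-orbital integrals, and so it preserves matching and type. This gives (L).

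For ($\Delta$), choose $\delta$ adapted to the $L_i^{\perp}$, and $a\geq0$ such that each $L_i^{\perp}(\delta)$ is a union of cosets of $p^aL_i^{\perp}$. Put $J_i=\exp(p^{m-a}L_i)$. For large $m$ the logarithm induces a group isomorphism $J_i/K_i\simeq p^{m-a}L_i/p^mL_i$. The characters of this group are
$$ \exp(Y)\mapsto\psi(\langle Y,Z\rangle),\qquad Z\in p^{-m}L_i^{\perp}/p^{a-m}L_i^{\perp}. $$
Let $\Xi_i$ consist of those with $Z\in\Omega_i:=p^{-m}\left(L_i^{\perp}(\delta)\right)$. It has the required size. Since $\Vol(p^{a-m}L_i^{\perp})=\Vol(J_i)^{-1}$, we have $e_i\circ\exp=\widehat{\id}_{\Omega_i}$. The functions $\id_{\Omega_i}$ match. They are of type $T$, because their support only meets the stable classes coming from $T$. Now apply Theorem \ref{thm:wald}.
\end{proof}

\section{Stable Trace Formulae}

Let $G_1,\dots,G_r$ be $k$-groups defining inner equivalent classes. Let $G_0$ be their quasi-split inner form, with root system $\Phi$ and Weyl group $W$. For a torus or a quasi-split group $H$ we write $k_H$ for its splitting field.

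Fix inner twists between $G_0$ and the $G_i$. At an archimedean place $v$ their classes in $H^1(k_v,G_{0,\ad})$ coincide. Indeed the $G_i$ are isomorphic over $k_v$, so it is enough to see that $\Aut(G_1)(k_v)\to\Out(G_1)(k_v)$ is onto for real $v$. This is standard for compact groups. In rank one the target is non-trivial only for $\mathrm{SU}(n,1)$ and $\mathrm{Spin}(2n-1,1)$, where it is generated by complex conjugation of matrices and by a reflection, respectively.

Let $\Sigma$ be a finite set of finite places outside which the classes of the twists coincide. For $v\notin\Sigma$ we identify the groups $G_i(k_v)$ compatibly with the twists, and for almost all $v$ with the integral structures. We give them the same measures, and use those of \S 2 on $\Sigma$. Write $G_{\infty}$ for the common archimedean group. All our levels are products $K_i=\prod_vK_{i,v}$ over the finite places such that
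\begin{equation}\label{eq:level}
\begin{gathered}
K_{i,v}\text{ is independent of $i$ for } v\notin\Sigma,\qquad \Vol K_{i,v}\text{ is independent of $i$ for } v\in\Sigma,\\
\text{almost all factors are hyperspecial, and some factor is torsion-free.}
\end{gathered}
\end{equation}
Put $\Gamma_i=G_i(k)\cap K_i$. It embeds in $\mathcal{G}$, and $M_i=\Gamma_i\backslash\X$ is a manifold in the $i$-th class. Strong approximation gives
\begin{equation}\label{eq:sa}
 G_i(k)\backslash G_i(\A)/K_i=\Gamma_i\backslash G_{\infty}.
\end{equation}
The Tamagawa numbers $\tau(G_i)$ equal $1$ \cite{Ko88}, so the $M_i$ have the same volume.

\begin{theorem}\label{thm:stab}
Let $G$ be one of the $G_i$, let $f=\otimes_v f_v\in C_c^{\infty}(G(\A))$, and write $f^H=\otimes_vf_v^H$ for its transfer to an endoscopic datum $H$.

\noindent (1) The trace of $f$ on $L^2(G(k)\backslash G(\A))$ equals $ST^{G_0}(f^{G_0})+\sum_{H\neq G_0}\iota(G,H)\,ST^H(f^H)$. The sum is over elliptic endoscopic data, and the $ST^H$ are stable distributions independent of $i$.

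\noindent (2) Let $\gamma_0\in G_0(k)$ be strongly regular with anisotropic centralizer $T$, and give $T(\A)$ its Tamagawa measure. Then
$$ \sum_{\gamma}\tau(T)\,O_{\gamma}(f)=SO_{\gamma_0}(f)+\sum_{\kappa\neq1}O^{\kappa}_{\gamma_0}(f), $$
where $\gamma$ runs over the classes of $G(k)$ stably conjugate to $\gamma_0$. Each term with $\kappa\neq1$ is a stable orbital integral of $f^H$, for some $H\neq G_0$ to which $T$ transfers.

\noindent (3) If $K_v$ is hyperspecial and $k_H/k$ is ramified at $v$, the transfer of $\id_{K_v}$ to $H$ vanishes.
\end{theorem}
\begin{proof}
Since $G$ is anisotropic, its trace formula has only elliptic terms. Parts (1) and (2) are \cite[Theorem 9.6]{Ko86} and its proof, and (3) is \cite[Proposition 7.5]{Ko86}. The hypotheses made there on Tamagawa numbers, the Hasse principle and transfer are now theorems; see \cite{Ko88,PlR,LS,Wa,Ng}.
\end{proof}

We shall use the following standard facts about an endoscopic datum $H$, with Weyl group $W_H\subset W$. The extension $k_H/k$ is Galois of degree at most $\lvert\Aut\Phi\rvert$. A field which splits a maximal torus of $H$ splits $H$. Over a field which splits $H$, the Galois group acts on the characters of a maximal torus through $W_H$. Finally, $W_H=W$ only for $H=G_0$. We also recall Jordan's lemma: a subgroup of a finite group which meets every conjugacy class is the whole group.

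\subsection{Eigenvalues}

Let $S_0\supset\Sigma$ be a finite set of finite places outside which the $G_i$ are unramified.

\begin{lemma}\label{lem:aux}
There are a non-empty finite set $S_1$ of finite places, disjoint from $S_0$, and maximal $k_v$-tori $T_v\subset G_0$ for $v\in S_1$, with the following property. If $k_H/k$ is unramified at all finite places outside $S_0\cup S_1$ and every $T_v$ transfers to $H$, then $H=G_0$.
\end{lemma}
\begin{proof}
For each conjugacy class $w$ of $W$ choose a different place $v_w\notin S_0$ which splits completely in $k_{G_0}$. Let $T_{v_w}$ be an unramified torus on which Frobenius acts by $w$. Put $S'=S_0\cup\{v_w\}_w$.

By Hermite's theorem there are finitely many Galois extensions $E/k$ of degree at most $\lvert\Aut\Phi\rvert$ which are unramified at the finite places outside $S'$. For each such $E\not\subset k_{G_0}$ choose a place $v_E\notin S'$ which splits completely in $k_{G_0}$ but not in $E$. Let $T_{v_E}$ be a split torus. Let $S_1$ consist of all $v_w$ and $v_E$.

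If $H$ is as in the statement, every $v_E$ splits completely in $k_H$. So $k_H$ is unramified outside $S'$ and differs from every $E\not\subset k_{G_0}$. Hence $k_H\subset k_{G_0}$, and $H$ is split at each $v_w$. It follows that $W_H$ meets each class $w$, so $W_H=W$.
\end{proof}

\begin{proposition}\label{prop:eig}
Choose the levels \eqref{eq:level} as follows. For $v\in\Sigma$, the $K_{i,v}$ are as in Proposition \ref{prop:group} ($\Delta$). For $v\in S_1$, the common group is as in Proposition \ref{prop:group} ($\Delta$) with $r=1$ and $T=T_v$. Outside $S_0\cup S_1$ it is hyperspecial. Then
$$ d_{\Delta}(M_i,M_j)\leq\lvert\Sigma\cup S_1\rvert\cdot\eta. $$
\end{proposition}
\begin{proof}
For $v\notin\Sigma\cup S_1$ put $J_{i,v}=K_{i,v}$, $\Xi_{i,v}=\{1\}$ and $e_{i,v}=\id_{K_{i,v}}/\Vol K_{i,v}$. Let $J_i$, $\Xi_i$ and $e_i$ be the products over all finite places. Then $e_i$ acts on $L^2(G_i(k)\backslash G_i(\A))$ as an orthogonal projection. By \eqref{eq:sa}, its image $\Pi_i$ is a non-zero $G_{\infty}$-subrepresentation of $L^2(\Gamma_i\backslash G_{\infty})$.

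Let $f_i=f_{\infty}\otimes e_i$ with $f_{\infty}\in C_c^{\infty}(G_{\infty})$. For $H\neq G_0$ the transfer $f_i^H$ vanishes. Indeed, by Lemma \ref{lem:aux}, either Theorem \ref{thm:stab} (3) applies at some place, or some $T_v$ does not transfer to $H$ while $e_{i,v}$ is of type $T_v$. With $c_i=\prod_{v\in\Sigma}c_{i,v}$, the functions $c_if_i$ have a common transfer to $G_0$. By Theorem \ref{thm:stab} (1),
$$ c_i\Tr\Pi_i(f_{\infty})=c_j\Tr\Pi_j(f_{\infty}). $$
Both traces are positive when $f_{\infty}=h*h^*$ and $h$ is close enough to the Dirac mass. As $\lvert c_i\rvert=\lvert c_j\rvert=1$, we get $c_i=c_j$. Linear independence of characters now gives $\Pi_i\simeq\Pi_j$.

Put $\Lambda_i=G_i(k)\cap J_i$. It is torsion-free, and $\Lambda_i/\Gamma_i\simeq J_i/K_i$ by strong approximation. The space $L^2(M_i)$ is the sum of the spaces of sections of $[J_i:K_i]$ flat unitary line bundles on $\Lambda_i\backslash\X$. The vectors of $\Pi_i$ fixed by a maximal compact subgroup of $G_{\infty}$ make up $\lvert\Xi_i\rvert$ of these summands. All the line bundles have the same Weyl law. So the eigenvalues coming from $\Pi_i$, which are the same for all $i$, have density
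$$ \lvert\Xi_i\rvert/[J_i:K_i]\geq1-\lvert\Sigma\cup S_1\rvert\cdot\eta $$
in the spectrum of $M_i$.
\end{proof}

\subsection{Lengths}

Write $\ell(\gamma)$ for the translation length of $\gamma\in\mathcal{G}$. For semisimple $\gamma$ we have
\begin{equation}\label{eq:len}
 e^{c\,\ell(\gamma)}=\max_{\alpha\in\Phi}\lvert\alpha(\gamma)\rvert,
\end{equation}
where $c>0$ depends only on $\X$. The number of primitive closed geodesics of length at most $x$ is asymptotic to $e^{hx}/hx$, where $h$ depends only on $\X$. The non-primitive ones are negligible. We also use the Chebotarev theorem for geodesics \cite{PP}: the primitive conjugacy classes of $\Gamma$, ordered by length, equidistribute in every finite quotient of $\Gamma$.

Let $\Gamma$ be any torsion-free lattice in the class defined by $(k,G)$. It lies in the commensurator, hence in $G_{\ad}(k)$. Let $d=[k:\Q]$, and let $E\supset k$ be a finite Galois extension of $\Q$ which splits $G$. Call an element \emph{$E$-generic} if it is strongly regular in the adjoint group, with centralizer $T$, and $\Gal(\Qb/E)$ acts on $\bigoplus_{\sigma:k\to\Qb}X^*(T^{\sigma})$ through the whole of $W^d$. This depends only on the stable class. The next lemma is the sieve argument of \cite{JKZ}, applied to geodesics.

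\begin{lemma}\label{lem:gen}
The $E$-generic classes have density one among the primitive classes of $\Gamma$.
\end{lemma}
\begin{proof}
Put $R=\mathrm{Res}_{k/\Q}G_{\ad}$. Let $P$ be a finite set of large primes which split completely in $E$. For $p\in P$ the group $R$ is split over $\Z_p$, and $\Gamma\subset R(\Z_p)$. Let $R(\Fp)^+$ be the image of the $\Fp$-points of the simply connected cover. By strong approximation, the image of $\Gamma$ in $\prod_{p\in P}R(\Fp)$ contains $\prod_{p\in P}R(\Fp)^+$.

Fix $w\in W^d$, with centralizer $Z(w)$. There are $\lvert R(\Fp)\rvert/(\lvert T_w(\Fp)\rvert\lvert Z(w)\rvert)$ maximal $\Fp$-tori $T_w$ with Frobenius class $w$. By Lang's theorem each $T_w(\Fp)$ maps onto $R(\Fp)/R(\Fp)^+$. Hence their strongly regular elements form a proportion $\lvert Z(w)\rvert^{-1}+O(1/p)$ of every coset of $R(\Fp)^+$.

If $\gamma$ reduces to such an element, then $\gamma$ is strongly regular and a Frobenius element at $p$ acts through a conjugate of $w$. By the Chebotarev theorem for geodesics, the classes for which this happens at no $p\in P$ have density at most $(1-\tfrac12\lvert W\rvert^{-d})^{\lvert P\rvert}$. Let $\lvert P\rvert\to\infty$, vary $w$, and apply Jordan's lemma.
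\end{proof}

To compare multiplicities of lengths we write them as adelic stable orbital integrals. For principal congruence subgroups of quaternion algebras over $\Q$ this is done in \cite[\S\S 3--4]{TWYY}.

\begin{proposition}\label{prop:len}
Suppose the levels satisfy \eqref{eq:level}, and that for $v\in\Sigma$ the $K_{i,v}$ are as in Proposition \ref{prop:group} (L), with constant $\delta_v$. Then $d_L(M_i,M_j)\leq\lvert\Sigma\rvert\cdot\eta$.
\end{proposition}
\begin{proof}
Let $S$ be a finite set of places, containing the archimedean ones, outside which the levels are hyperspecial. Take $E$ large enough to split all the $G_i$ and to contain every extension of $k$ of degree at most $\lvert\Aut\Phi\rvert$ unramified outside $S$. Call a stable class $\gamma_0\in G_0(k)$ \emph{good} if it is $E$-generic and $\lvert D(\gamma_0)\rvert_v\geq\delta_v$ for all $v\in\Sigma$. Its centralizer $T$ is then anisotropic. Every strongly regular element of $\Gamma_i$ determines a stable class of $G_0(k)$, since $G_0$ is quasi-split and simply connected.

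Apply Theorem \ref{thm:stab} (2) to a good class and to $f_i=f_{\infty}\otimes\id_{K_i}/\Vol K_i$. The terms with $\kappa\neq1$ vanish. Otherwise $k_H\subset E$ by Theorem \ref{thm:stab} (3), and genericity would force $W_H=W$. Rewriting the left hand side by \eqref{eq:sa}, we get
\begin{equation}\label{eq:mult}
 \sum_{[\gamma]}\Vol(\Gamma_{i,\gamma}\backslash T_{\infty})\,O_{\gamma}(f_{\infty})
 =SO_{\gamma_0}(f_{\infty})\prod_{v<\infty}\frac{SO_{\gamma_0}(\id_{K_{i,v}})}{\Vol K_{i,v}}.
\end{equation}
Here $[\gamma]$ runs over the classes of $\Gamma_i$ stably conjugate to $\gamma_0$, and $\Gamma_{i,\gamma}$ is the centralizer. For $v\in\Sigma$ we may replace $K_{i,v}$ by $K_{i,v}(\delta_v)$ in the orbital integral. So the right hand side is independent of $i$.

The stable class contains finitely many conjugacy classes of $G_{\infty}$, all closed. Choose $f_{\infty}$ with orbital integral $1$ on each of them. The group $\Gamma_{i,\gamma}$ is generated by the primitive element $\gamma^{\circ}$ underlying $\gamma$. The group $T_{\infty}$ acts on the axis of $\gamma$ through all translations, with compact kernel. Hence $\Vol(\Gamma_{i,\gamma}\backslash T_{\infty})$ is a constant times $\ell(\gamma^{\circ})$. By \eqref{eq:len}, this constant and $\ell(\gamma)$ depend only on $\gamma_0$. We conclude from \eqref{eq:mult} that
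$$ \widetilde{m}(t):=\sum_{\substack{[\gamma]\subset\Gamma_i\text{ good}\\ \ell(\gamma)=t}}\frac{\ell(\gamma^{\circ})}{t} $$
is independent of $i$.

The sum $\sum_{t\leq x}\lvert m^L_{M_i}(t)-\widetilde{m}(t)\rvert$ is at most the number of classes of length at most $x$ which are not primitive or not good. The group $\Gamma_i$ is dense in $K_i$, and $K_{i,v}(\delta_v)$ is a compact open set stable under conjugation by $K_{i,v}$. By the Chebotarev theorem for geodesics and Lemma \ref{lem:gen}, that number is at most $(\lvert\Sigma\rvert\eta+o(1))e^{hx}/hx$. Insert this bound for $i$ and $j$ into \eqref{eq:dist}.
\end{proof}

\section{Proof of Main Theorems}

\begin{proof}[Proof of Theorem \ref{thm:dich} (1)]
Fix $\Sigma$, $S_0$ and $S_1$ as in \S 3, and then take $\eta<\min(1,\epsilon)/\lvert\Sigma\cup S_1\rvert$. For $*=L$, apply Proposition \ref{prop:group} to the lattices of Proposition \ref{prop:lat} (1), and use Proposition \ref{prop:len}. For $*=\Delta$, apply it to the duals of these lattices, and use Proposition \ref{prop:eig}.
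\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take a prime $d>\max(r,3)$ and a number field $k$ of degree $d$. We take $k$ totally real, except when $\X$ is real hyperbolic $3$-space, where $k$ has exactly one complex place. By \cite{BH} there is a simply connected $k$-group $G$ with the required archimedean forms. It is anisotropic, being compact at some place. Let $G_0$ be its quasi-split inner form.

Let $N$ be the Galois closure of $k_{G_0}$ over $\Q$, and let $g\in\Gal(N/\Q)$ have order $d$. The elements which fix every embedding of $k$ form a subgroup of a product of copies of the symmetric group on three letters. So $g$ permutes the $d$ embeddings cyclically. A prime $p$ with Frobenius class $g$ is inert in $k$, and the place $v$ above it splits completely in $k_{G_0}$. This gives an infinite set $\mathcal{V}$ of places with $[k_v:\Q_p]=d$ at which $G$ is split.

The group $G$ is of classical type, so its center is non-trivial. By Kneser's theorem \cite[\S 6.4]{PlR} there is a non-trivial class $x_v\in H^1(k_v,G_{\ad})$ for each $v\in\mathcal{V}$, and it defines a non-split group. By \cite[Proposition 2.6]{Ko86} there is an exact sequence
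$$ H^1(k,G_{\ad})\to\bigoplus_vH^1(k_v,G_{\ad})\to A, $$
where $A$ is a finite abelian group and the last map is a sum of local maps. Infinitely many $x_v$ have the same image in $A$. Among their places choose disjoint sets $\Sigma_1,\dots,\Sigma_r$ of cardinality $\lvert A\rvert$. We obtain inner twists $G_i$ of $G$ with local class $x_v$ on $\Sigma_i$ and trivial class at all other places.

If the classes of $G_i$ and $G_j$ were commensurable, an automorphism of $k$ would carry one group to the other \cite[Proposition 2.5]{PR}. Such an automorphism fixes the inert places. For $i\neq j$ this is impossible, since $G_j$ is split on $\Sigma_i$ and $G_i$ is not.

Put $\Sigma=\bigcup_i\Sigma_i$, and choose $S_0$, $S_1$ and $\eta$ as in the previous proof. Since $d>r$, Proposition \ref{prop:lat} (2) applies at every $v\in\Sigma$. It gives groups $K_{i,v}$ with both properties (L) and ($\Delta$). Complete them to levels as in Proposition \ref{prop:eig}. Then Propositions \ref{prop:eig} and \ref{prop:len} apply to the same manifolds.
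\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dich} (2)]
We recover the inner class from the Galois conjugates of one generic length, in the spirit of \cite{CHLR,PR}. Let $(k,G)$ and $(k',G')$ be the data of $M$ and $M'$. Let $E/\Q$ be a finite Galois extension which contains both fields and splits both groups. We claim that an $E$-generic class $\gamma$ of $M$ and an $E$-generic class $\gamma'$ of $M'$ never have the same length. Granting this, $\min(m^L_M(t),m^L_{M'}(t))$ is at most the number of non-generic primitive classes of length $t$ in the two manifolds. Lemma \ref{lem:gen} then gives $d_L(M,M')=1$.

Let $T$ be the centralizer of $\gamma$, and view $\Qb$ inside $\C$. Evaluation at the conjugates of $\gamma$ gives a $\Gal(\Qb/\Q)$-equivariant map
$$ \bigoplus_{\sigma:k\to\Qb}X^*(T^{\sigma})\otimes\Q\longrightarrow\Qb^{\times}\otimes\Q, $$
which is non-zero by \eqref{eq:len}. By genericity the summands are irreducible and pairwise non-isomorphic under $\Gal(\Qb/E)$. They are permuted transitively by $\Gal(\Qb/\Q)$. So the source is irreducible and the map is injective. Call its image $V=\bigoplus_{\sigma}V_{\sigma}$, and define $T'$ and $V'$ in the same way for $\gamma'$.

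Suppose $\ell(\gamma)=\ell(\gamma')$. For a suitable root $\alpha$ we have $e^{2c\ell(\gamma)}=\alpha(\gamma)\overline{\alpha(\gamma)}$, and similarly for $\gamma'$. This number is a non-zero element of $V\cap V'$. Hence $V=V'$, and the two decompositions into $\Gal(\Qb/E)$-isotypic components agree.

The linear form $\log\lvert\cdot\rvert$ is non-zero on $V_{\sigma}$ exactly when $\sigma$ induces $v_0$, because $G$ is compact at the other archimedean places. After possibly applying complex conjugation to $(k',G')$, we therefore have $V_{\mathrm{id}}=V'_{\mathrm{id}}$. The stabilizer of this subspace is $\Gal(\Qb/k)$, so $k=k'$. The kernel of the action of the stabilizer is $\Gal(\Qb/k_T)$, so $k_T=k_{T'}$.

Let $G_0$ and $G_0'$ be the quasi-split inner forms. The elements of $\Gal(k_T/k)$ which act through $W$ form $\Gal(k_T/k_{G_0})$. By genericity this subgroup is the image of $\Gal(\Qb/E)$. Thus
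$$ k_{G_0}=k_T\cap E=k_{T'}\cap E=k_{G_0'}. $$
The groups $G_0$ and $G_0'$ have the same Dynkin type and the same splitting field, so they are isomorphic. This contradicts the hypothesis and proves the claim.
\end{proof}

\begin{remark}
For incommensurable arithmetic surfaces one always has $d_L>0$, so the $\epsilon$ in Theorem \ref{thm:main} cannot be removed. Indeed we may assume $k=k'$, and that at some finite place $v$ the group $G$ is split while $G'$ is not. By the Chebotarev theorem for geodesics, $v$ splits in $k_T$ for a positive proportion of the generic classes of $M$. It splits in no $k_{T'}$. By the last proof, the lengths of these classes are not lengths of generic classes of $M'$.
\end{remark}

\end{document}
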